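\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,pifont,enumitem}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\LL}{\mathscr L}
\newcommand{\ch}{\mathsf c}
\newcommand{\Ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}

\title[The Boltzmann equation on Lipschitz domains]{The Boltzmann equation on Lipschitz domains with arbitrary Maxwell boundary conditions}
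\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Maxwellian is exponentially stable for the hard-sphere Boltzmann equation in every bounded Lipschitz domain of $\R^3$, for every measurable accommodation coefficient with values in $[0,1]$ and every Knudsen number. This includes pure specular reflection in non-convex domains. The solutions are global and unique, and they decay in weighted $L^p$ spaces for all finite $p$. We reach $p=\infty$, with polynomial weights of any degree $q>6$, under mild additional assumptions. These hold in all analytic domains, and in all piecewise $C^2$ domains when the accommodation coefficient has a positive lower bound.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider a dilute gas of hard spheres in a bounded vessel whose wall reflects each particle either specularly or diffusively. R.~Medina \cite{Med} proved global well-posedness and exponential decay near equilibrium for small Knudsen numbers, in two situations: a smooth vessel with an accommodation coefficient bounded away from zero, and a circular cylinder with diffusive bases and a specular side.

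Here we remove the restrictions on the Knudsen number, on the accommodation coefficient and on the shape of the vessel. The main tool is an estimate on the billiard flow which holds in any Lipschitz domain and multiplies integrability exponents by $9/4$. As $9/4>2$, it controls the quadratic collision operator without any pointwise bound.

\subsection{Framework}
Let $\Omega\subset\R^3$ be a bounded connected Lipschitz domain, that is, locally the region above a Lipschitz graph. Let $n$ be its outward normal and $\OO=\Omega\times\R^3$. For a Knudsen number $\eps\in(0,\infty)$, the density $F(\tau,x,v)$ solves
\begin{equation}\label{BE}
\eps\partial_\tau F=-v\cdot\nabla_xF+\eps^{-1}Q(F,F)\quad\text{in }(0,\infty)\times\OO,\qquad F|_{\tau=0}=F_0 .
\end{equation}
The collision operator is $Q(G,H)=Q^+(G,H)-\frac12(\nu[G]H+\nu[H]G)$, where
\[
Q^+(G,H)=\int_{\R^3}\int_{\Sp}|(v-v_*)\cdot\theta|\,G(v')H(v_*')\dd\theta\dd v_*,\qquad \nu[G]=2\pi\int_{\R^3}|v-v_*|G(v_*)\dd v_*,
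\]
$v'=v-((v-v_*)\cdot\theta)\theta$ and $v_*'=v+v_*-v'$. Let $M=(2\pi)^{-3/2}e^{-|v|^2/2}$ and let $\iota:\partial\Omega\to[0,1]$ be measurable. For $x\in\partial\Omega$ and $n\cdot v<0$ we impose the \emph{Maxwell boundary condition}
\begin{equation}\label{BC}
F(v)=(1-\iota(x))\,F(v-2(n\cdot v)n)+\iota(x)\sqrt{2\pi}\,M(v)\int_{\R^3}F(u)(n\cdot u)_+\dd u .
\end{equation}
Solutions are understood in the mild sense of Subsection~\ref{ssec:mild}.

The conserved quantities form a space $\mathcal I$. If $\iota>0$ on a set of positive area, $\mathcal I$ consists of the constants. Otherwise it is spanned by $1$, $|v|^2$ and the functions $b(x)\cdot v$, where $b$ is an infinitesimal rigid motion tangent to $\partial\Omega$. We make the usual normalization
\begin{equation}\label{cons}
\int_\OO(F_0-M)\,\psi\dd x\dd v=0\qquad\text{for all }\psi\in\mathcal I .
\end{equation}

Our first theorem needs nothing more. For the second we use two notions of regularity. We call $\Omega$ \emph{piecewise $C^2$} if $\partial\Omega$ is contained in finitely many properly embedded $C^2$ surfaces without boundary and, off a closed set of zero area, coincides locally with one of them. Let $d$ be the signed distance to the boundary, positive inside. A bounded domain of $\R^3$ or $\R^2$ is \emph{of finite type} if, for some $l\ge2$, its boundary is $C^{l+1}$ and the restriction of $d$ to a line never has a zero of order larger than $l$. Uniformly convex $C^3$ domains are of finite type. So is every bounded analytic domain, because its boundary contains no line. We consider four alternative assumptions.
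\begin{enumerate}[leftmargin=*,label=(G\arabic*)]
\item $\Omega$ is piecewise $C^2$ and $\iota\ge\iota_0$ for some $\iota_0>0$.
\item $\Omega$ is of finite type.
\item $\Omega$ is the product of an interval and a planar domain of finite type.
\item $\Omega$ is $C^2$ and $\eps\le\eps_0$, where $\eps_0>0$ depends only on $\Omega$ and on the weight.
\end{enumerate}
In (G1)--(G3) the Knudsen number is arbitrary, and in (G2)--(G4) the coefficient $\iota$ is arbitrary.

\subsection{Main results and discussion}
Write $\la v\ra=(1+|v|^2)^{1/2}$ and $\|g\|_{L^\infty_\omega}=\|\omega g\|_{L^\infty(\OO)}$. We call \emph{strongly confining} the weights
\[
w=w_k=\la v\ra^ke^{\zeta|v|^2},\qquad k\ge5,\quad\zeta\in[1/4,1/2).
\]
The \emph{admissible} weights $\omega$ are these, together with $\la v\ra^q$ for $q>6$, $e^{\zeta|v|^s}$ for $s\in(0,2)$ and $\zeta>0$, and $e^{\zeta|v|^2}$ for $\zeta\in(0,1/2)$.

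\begin{theo}\label{thm1}
For every bounded connected Lipschitz domain $\Omega$ and every measurable $\iota:\partial\Omega\to[0,1]$ there is $\lambda_0>0$ with the following property. For every $\eps>0$ and every strongly confining weight $w$ there is $\eta>0$ such that, if $F_0\ge0$ satisfies \eqref{cons} and $\|F_0-M\|_{L^\infty_w}\le\eta$, then \eqref{BE}--\eqref{BC} has a global mild solution $F\ge0$ satisfying, for all $p\in[1,\infty)$,
\begin{equation}\label{decay1}
\int_\Omega\ \sup_{\tau\ge0}\Big[e^{\frac{p\lambda_0\tau}{1+\eps^2}}\int_{\R^3}\big|w\,(F-M)(\tau,x,v)\big|^p\frac{\dd v}{\la v\ra^6}\Big]\dd x\le C_p\,\|F_0-M\|_{L^\infty_w}^p .
\end{equation}
Its traces are integrable for the flux measure, locally in time. It is unique among the nonnegative mild solutions for which the left side of \eqref{decay1}, restricted to any bounded time interval, is finite for all $p$.
\end{theo}

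\begin{theo}\label{thm2}
Let $\omega$ be admissible and assume in addition one of {\rm(G1)--(G4)}. There are $\eta,C>0$ such that, if $F_0$ satisfies \eqref{cons} and $\|F_0-M\|_{L^\infty_\omega}\le\eta$, then \eqref{BE}--\eqref{BC} has a unique global mild solution with $\sup_\tau\|F(\tau)-M\|_{L^\infty_\omega}\le C\eta$. It is nonnegative if $F_0$ is, and
\[
\|F(\tau)-M\|_{L^\infty_\omega}\le Ce^{-\frac{\lambda_0\tau}{2(1+\eps^2)}}\|F_0-M\|_{L^\infty_\omega}\qquad\forall\tau\ge0 .
\]
\end{theo}

Let us compare these statements with earlier work. The $L^2$--$L^\infty$ theory in bounded domains is due to Y.~Guo \cite{Guo}, who treated specular reflection in strictly convex analytic domains. C.~Kim and D.~Lee extended it to uniformly convex $C^3$ domains \cite{KL1} and to periodic cylinders with analytic cross-section \cite{KL2}. With G.~Ko \cite{KKL} they handled solid tori of revolution with strictly convex analytic section, and that paper describes the general non-convex problem in three dimensions as open. Theorem~\ref{thm1} with $\iota=0$ gives existence, uniqueness and stability in all Lipschitz domains. Theorem~\ref{thm2} gives the usual $L^\infty$ form of the result in all analytic ones.

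For Maxwell conditions at a fixed Knudsen number, M.~Briant and Y.~Guo \cite{BG} require a constant $\iota>\sqrt{2/3}$, in $C^1$ domains. Case (G1) removes this threshold in piecewise $C^2$ domains. H.~Chen and R.~Duan \cite{CD} treat a particular arrangement of specular and diffusive walls. For small $\eps$, Y.~Guo, J.~Jung and F.~Zhou \cite{GJZ} allow any constant $\iota\in[0,1]$ in $C^3$ domains by a stretching method, on which \cite{Med} and its non-isothermal sequel \cite{Med2} are built.

The two settings of \cite[Theorem 1.1]{Med} are special cases of (G1) and (G3). Theorem~\ref{thm2} extends that result to all $\eps$ and to measurable $\iota$, and it keeps a decay rate which is uniform as $\eps\to0$. It also lowers the polynomial threshold, which is larger than $66$ in \cite{Med} and blows up as $\iota_0\to0$, to $6$.

Three limitations should be stated. We do not know whether \eqref{decay1} holds for $p=\infty$, or with polynomial weights, in every Lipschitz domain. Our constants, unlike those of \cite{BG,Med}, come partly from compactness arguments. Finally, $\eta$, $C$ and $C_p$ depend on $\eps$, so we do not recover the fluid limit of \cite{GJZ}.

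\subsection{Transformation of the problem}
Set $t=\tau/\eps$, $\kappa=1/\eps$ and $f=F-M$. Let $\nu=\nu[M]$, which is comparable to $\la v\ra$, and $\nu_0=\inf\nu>0$. Put
\[
Kf=2Q^+(M,f)-M\nu[f],\qquad\LL=K-\nu,\qquad\Gamma(f)=Kf+Q^+(f,f).
\]
With $D_t=\partial_t+v\cdot\nabla_x$, Equation \eqref{BE} takes either of the forms
\begin{equation}\label{PBE}
D_tf=\kappa\LL f+\kappa Q(f,f),\qquad\qquad D_tf+\kappa\nu[F]f=\kappa\Gamma(f).
\end{equation}
Every transport equation below carries the boundary condition \eqref{BC}. We set $\lambda=\lambda_0\kappa/(1+\kappa^2)$, so that $\lambda t=\lambda_0\tau/(1+\eps^2)$.

\subsection{Strategy for the proof of the main results}\

\step{\ding{172} Hypocoercivity.} We prove decay in $L^2$ from the macroscopic equations and compactness, as in \cite{Guo}. The elliptic regularity used in \cite{BCMT,Med} is replaced by Ne\v cas's inequality in space and time. Inequalities of this kind were used for hypocoercivity in \cite{AAMN,DHHM}.

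\step{\ding{173} Gain of integrability.} The classical argument, which goes back to Vidav \cite{Vid}, needs the trajectories issued from \emph{every} point to spread out. We prove a statement about sets of trajectories instead. Take a set of chords of measure $h$, and mark the points through which many of them pass. The trajectories that spend a sizeable time among marked points have measure $O(h^{12/5})$. The proof uses two classical bounds for the X-ray transform: the gain of half a derivative, which underlies the averaging lemmas of \cite{GLPS}, and Drury's bound \cite{Dru}.

\step{\ding{174} The nonlinear problem.} As in \cite{DW}, the gain term is controlled by a velocity integral of $f$, to which \ding{173} applies. The loss term is not an average, but it has a sign because $F\ge0$. We show that the places where it fails to damp contribute only a quadratic error.

\step{\ding{175} The endpoint $p=\infty$.} Under (G1)--(G4) most trajectories have a bounded number of reflections. The points whose trajectories do not spread regularly then lie near a compact null set, and one more collision avoids that set. In particular we need not exclude grazing trajectories. Weaker weights are reached by the splitting method of \cite{GMM,BG}.

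\subsection{Organisation of the paper}
Section~\ref{sec:transport} describes the trajectories and Section~\ref{sec:hypo} gives the $L^2$ decay. The gain of integrability is proved in Section~\ref{sec:gain}. It yields the a priori estimates of Section~\ref{sec:apriori}, and Theorem~\ref{thm1} follows in Section~\ref{sec:proof1}. Sections~\ref{sec:Linfty} and~\ref{sec:proof2} contain the proof of Theorem~\ref{thm2}.

\subsection{Notation}
Suprema of measurable functions are essential suprema. Unless stated otherwise, constants may depend on $\Omega$, $\iota$, $\kappa$, the weight and the exponents. Let $\varpi$ be the probability measure proportional to $\la v\ra^{-6}\dd v$, and $|f|_{k,p}=\|w_kf\|_{L^p(\varpi)}$. Let $\HH=L^2(\OO;M^{-1}\dd x\dd v)$, and let $P$ be the orthogonal projection of $\HH$ onto $\mathcal IM$. It extends to all functions with two finite moments, and \eqref{cons} reads $Pf_0=0$.

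\section{Transport equations with Maxwell boundary conditions}\label{sec:transport}

We represent solutions by random backward trajectories, as in \cite{Guo}; see \cite{CPSV} for random billiards in rough domains. Three standard properties of Lipschitz domains will be used, see \cite[Chapter 1]{Gri}.
\begin{enumerate}[leftmargin=*,label=(L\arabic*)]
\item Each boundary point is the vertex of an open cone in $\Omega$ of fixed aperture and height.
\item There is a smooth vector field $\mathbf N$ with $\mathbf N\cdot n\ge1$ almost everywhere on $\partial\Omega$.
\item The area of $\partial\Omega\cap B(x,r)$ is at most $Cr^2$, and $|\{0<d<r\}|\le Cr$.
\end{enumerate}

\subsection{Backward trajectories}
A \emph{chord} $\ch$ is a component of the intersection of $\Omega$ with an oriented line. It is determined by its origin $y\in\partial\Omega$ and its direction $\theta$. Put $\beta(\ch)=|n(y)\cdot\theta|$ and $\mathrm d\mu=\beta\dd S(y)\dd\theta$. By the area formula, almost every line meets $\partial\Omega$ transversally at finitely many points, and
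\begin{equation}\label{lines}
\int\phi\dd\mu=\int_{\Sp}\int_{\theta^\perp}\sum_{\ch\subset z+\R\theta}\phi(\ch)\dd z\dd\theta .
\end{equation}
We write $\ch(x,\theta)$ for the chord through $x$ with direction $\theta$.

The path $Z_\sigma$ starts at $x$ in the direction $\theta$ and moves with unit speed. Its direction is denoted by $\Theta_\sigma$. On reaching $y\in\partial\Omega$ it is reflected specularly with probability $1-\iota(y)$. Otherwise the reflection is \emph{diffusive}, and a new inward direction is drawn with density $|n(y)\cdot\theta|/\pi$. Let $\sigma_i$ be the length travelled up to the $i$-th reflection and $\ch_i$ the chord that starts there.

By \eqref{lines}, passing from the origin of a chord to its end preserves the flux measure, and so do both reflection laws. Hence the finite measure $\mu$ is invariant for the chain $(\ch_i)$. For almost every starting point the chain is therefore defined forever, and $\sigma_i\to\infty$ almost surely by Poincar\'e's recurrence theorem. The process $(Z,\Theta)$ is the suspension of this chain, so it preserves $\mathrm dx\dd\theta$. We denote expectations by $E_{x,\theta}$, and we use $\mathbb E$ and $\mathbb P$ when $(x,\theta)$ is uniformly distributed. By stationarity,
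\begin{equation}\label{campbell}
\mathbb E\sum_{\sigma_i\le1}\phi(\ch_i)=\frac1{4\pi|\Omega|}\int\phi\dd\mu .
\end{equation}

Given $(x,v)$, we run along the path issued from $(x,-v/|v|)$ with speed $r_0=|v|$ until the first diffusive reflection, and with speed $r_j$ after the $j$-th one. The $r_j$, $j\ge1$, have density $\frac12r^3e^{-r^2/2}$ and are independent of each other and of the path. Let $X_s$ be the position at time $s$ and $V_s=-\dot X_s$. By the same argument as above, $(X,V)$ is a Markov process defined for all times which preserves $M\dd x\dd v$. We write $E_{x,v}$ for its expectation, and
\[
\mathbf E_x=\int E_{x,v}\,\varpi(\mathrm dv),\qquad\|Y\|_{x,p}=(\mathbf E_x|Y|^p)^{1/p}.
\]

\begin{lem}\label{lem:moments}
The following bounds are uniform in the starting point.
\begin{enumerate}[leftmargin=*,label={\rm(\roman*)}]
\item The number $\mathsf d_L$ of diffusive reflections with $\sigma_i\le L$ has bounded moments of all orders. The expected number of diffusive reflections before time $s$ is at most $C(1+s)$. These bounds depend on $(\Omega,\iota)$ only through the cone in {\rm(L1)}.
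\item $\Lambda=\sum_{\sigma_i\le1}\big(\beta(\ch_i)+|\Theta_{\sigma_i+}-\Theta_{\sigma_i-}|\big)$ has bounded moments of all orders.
\end{enumerate}
\end{lem}

\begin{proof}
By (L1) there is $c>0$ such that each diffusive reflection is followed, with conditional probability at least $c$, by a chord of length at least $c$ travelled with speed at most $1$. This can happen at most $1+L/c$ times within length $L$, and $1+s/c$ times before time $s$. Comparison with a negative binomial law gives (i).

The bounded function $\mathbf N(Z_\sigma)\cdot\Theta_\sigma$ has bounded derivative between reflections. At a specular reflection $\Theta$ jumps by $-2\beta n$, so this function drops by at least $2\beta$. Hence $\Lambda\le C(1+\mathsf d_1)$, which gives (ii).
\end{proof}

Since $r_j$ is independent of the time of the $j$-th diffusive reflection, (i) gives for $\phi\ge0$
\begin{equation}\label{Vmom}
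E_{x,v}\,\phi(|V_s|)\le\phi(|v|)+C(1+s)\int_0^\infty\phi(r)r^3e^{-r^2/2}\dd r .
\end{equation}
For a weight $\omega$ put $W_s=(\omega M)(v)/(\omega M)(V_s)$. As $\omega M$ is bounded, \eqref{Vmom} gives
\begin{equation}\label{Wmom}
E_{x,v}W_s\le C(1+s)\ \text{ if $\omega$ is admissible},\qquad E_{x,v}W_s^2\le C(1+s)\ \text{ if }\omega=w_k,\ k\ge4 .
\end{equation}

\subsection{Mild solutions}\label{ssec:mild}
The free transport semigroup is $U(t)f=M\,E_{x,v}[(f/M)(X_t,V_t)]$. It is positive, it contracts $L^1(\OO)$, and $U(t)M=M$. Let $f_0\in L^1(\OO)$ and $g\in L^1((0,T)\times\OO)$. The \emph{mild solution} of $D_tf=g$ is
\[
f(t)=U(t)f_0+\int_0^tU(t-s)g(s)\dd s .
\]
For \eqref{PBE} this formula is required for all $T$, the gain and loss terms being separately integrable. By the Markov property, a mild solution solves the equation along almost every chord. Its values at the two ends, which are its traces, satisfy \eqref{BC}. Integration along chords gives Green's formula whenever the traces are integrable.

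Let $A\ge0$, with $AM$ and $Af$ integrable. Then $f$ is a mild solution of $D_tf+Af=g$ if and only if the Feynman--Kac formula holds:
\begin{equation}\label{FK}
\omega f(t,x,v)=E_{x,v}\Big[y_tW_t\,(\omega f_0)(X_t,V_t)+\int_0^ty_sW_s\,(\omega g)(t-s,X_s,V_s)\dd s\Big].
\end{equation}
Here $y_s=\exp(-\int_0^sA_{s'}\dd s')$ and $A_s=A(t-s,X_s,V_s)$. Indeed, put $h_s=(f/M)(t-s,X_s,V_s)$. To obtain \eqref{FK}, insert the mild formula into $E\int_0^tA_sy_sh_s\dd s$ and use $\int_0^sA_{s'}y_{s'}\dd s'=1-y_s$. For the converse, insert \eqref{FK} into $E\int_0^tA_sh_s\dd s$. By \eqref{Wmom}, if $\omega f_0$ and $\omega g$ are bounded, so are $\omega f$ and its traces, locally in time.

\subsection{Preliminary lemmas}
For $G\ge0$ on $\Omega$ we define
\[
Y_G=\int_0^\infty\frac{G(Z_\sigma)}{(1+\sigma)^2}\dd\sigma,\qquad\TT G(x)=\frac1{4\pi}\int_{\Sp}E_{x,\theta}Y_G\dd\theta,\qquad\TT_pG=\big(\TT(G^p)\big)^{1/p}.
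\]
The operator $\TT$ is positive, $\TT1=1$, and it preserves integrals over $\Omega$.

\begin{lem}\label{lem:speed}
Fix the initial position and direction $(x,\theta)$, and let $r_0$ be distributed as $|v|$ under $\varpi$. Then $E\int_0^TG(X_s)\dd s\le C(1+T)^2E_{x,\theta}Y_G$ with an absolute constant. Consequently, for $\gamma>0$,
\[
\mathbf E_x\int_0^TG(X_s)\dd s\le C(1+T)^2\,\TT G(x),\qquad\mathbf E_x\int_0^\infty e^{-\gamma s}G(X_s)\dd s\le C_\gamma\TT G(x).
\]
\end{lem}

\begin{proof}
Let $r(\sigma)$ and $s(\sigma)$ be the speed and the time at length $\sigma$, and let $\bar r$ be the mean of $r$ over $[0,\sigma]$. The Cauchy--Schwarz inequality gives $\sigma\le s(\sigma)\bar r$. Thus
\[
\Ind_{s\le T}\dd s\le\frac{(1+T)^2}{(1+\sigma)^2}\,\frac{(1+\bar r)^2}{r(\sigma)}\dd\sigma .
\]
Given the path, $\bar r$ is a convex combination of the $r_j$. The conditional expectation of the second fraction is therefore at most $\sup_{i,j}E[(1+r_i)^2/r_j]<\infty$.
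\end{proof}

Averaging over the initial speed also controls a supremum in time.

\begin{lem}\label{lem:time}
For $\cA\subset\R\times\Omega$ let $\cS_\cA(x)=\sup_t\mathbf E_x\int_0^\infty e^{-\gamma s}\Ind_\cA(t-s,X_s)\dd s$. Then $\cS_\cA\le1/\gamma$, and $\|\cS_\cA\|_{L^1(\Omega)}\to0$ as $|\cA|\to0$.
\end{lem}

\begin{proof}
Discard the part of the integral where one of $d(x)$, $\sigma$, $r_0$, $r(\sigma)$ lies outside $[\delta,1/\delta]$. It is bounded by a function of $x$, independent of $t$ and $\cA$, which tends to $0$ in $L^1$ as $\delta\to0$.

In the remaining part $\mathrm ds\le\mathrm d\sigma/\delta$. Fix $\sigma$, the path and $r_1,r_2,\dots$. A length at least $\delta$ is travelled with speed $r_0$, so $\partial s(\sigma)/\partial r_0\le-\delta^3$. The density of $r_0$ is bounded. Hence this part is at most $C\delta^{-4}\mathbf E_x\int_0^{1/\delta}a(Z_\sigma)\dd\sigma$ for all $t$, where $a(y)=|\{t:(t,y)\in\cA\}|$. By stationarity the integral of this bound over $\Omega$ is $C\delta^{-5}|\cA|$.
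\end{proof}

We turn to the gain operator. Carleman's representation
\[
Q^+(G,H)(v)=2\iint G(u)H(u')\,\delta_0\big((u-v)\cdot(u'-v)\big)\dd u\dd u'
\]
shows that $Q^+$ is symmetric. Write $u=v+r\theta$ with $r>0$, and $b=v\cdot\theta$. For a radial weight $\omega$,
\begin{equation}\label{carleman}
Q^+(G,\omega^{-1})(v)=2\int\frac{G(u)\Psi(b)}{|u-v|}\dd u,\qquad\Psi(b)=2\pi\int_{|b|}^\infty\frac{s\dd s}{\omega(s)},\qquad|u|^2+b^2=|v|^2+(b+r)^2 .
\end{equation}

\begin{lem}\label{lem:Q}
For $k\ge4$ we have $|\nu[f]|\le C\la v\ra|f|_{k,1}$ and
\[
w_k|Q^+(f,g)|\le C|f|_{k,14}|g|_{k,14},\qquad w_{k+1}|Q^+(f,g)|\le C|f|_{k,\infty}|g|_{k,\infty}.
\]
In particular $w_k|Kf|\le C|f|_{k,14}$.
\end{lem}

\begin{proof}
The bound on $\nu[f]$ is clear. For $\omega=w_k$ we have $\Psi(b)\le C/w_k(b)$. Since $\la v\ra\le\la u\ra+\la b\ra$, \eqref{carleman} gives $w_kQ^+(\phi/w_k,1/w_k)=\int j(v,u)\phi(u)\dd u$ with
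\[
0\le j\le Cr^{-1}\big(\la u\ra^{-k}+e^{-\zeta(b+r)^2}\la b\ra^{-k}\big).
\]
We integrate the second term in the polar coordinates $(r,\theta)$, using $\la u\ra\le\la v\ra\la b+r\ra$ and $\int_{\Sp}\la v\cdot\theta\ra^{-2}\dd\theta\le C/\la v\ra$. This gives
\[
\int j\dd u\le C\la v\ra^{-1},\qquad\int j^2\la u\ra^6\dd u\le C\la v\ra^5 .
\]
The first bound proves the estimate with $w_{k+1}$. By H\"older's inequality,
\[
\int j\phi\dd u\le C\Big(\int j\Big)^{5/7}\Big(\int j^2\la u\ra^6\Big)^{1/7}\|\phi\|_{L^7(\varpi)}\le C\|\phi\|_{L^7(\varpi)} .
\]
We conclude with $|Q^+(f,g)|^2\le Q^+(w_kf^2,1/w_k)\,Q^+(w_kg^2,1/w_k)$.
\end{proof}

\section{Hypocoercivity}\label{sec:hypo}

Since $K$ is bounded on $L^\infty_{w_k}$ for $k\ge4$, Picard iteration in \eqref{FK} solves $D_tf=\kappa\LL f$ uniquely in that space. We denote the solution by $S(t)f_0$. Green's formula gives $PS(t)=P$, and clearly $S(t)P=P$.

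\begin{theo}\label{thm:hypo}
There are $\lambda_0\in(0,\nu_0/8]$ and $C$, depending only on $\Omega$ and $\iota$, such that
\[
\|S(t)f_0\|_\HH\le Ce^{-3\lambda t}\|f_0\|_\HH,\qquad\lambda=\frac{\lambda_0\kappa}{1+\kappa^2},
\]
for all $\kappa>0$ and all $f_0\in L^\infty_{w_4}$ with $Pf_0=0$.
\end{theo}

Let $\Pi f=(a+b\cdot v+c|v|^2)M$ be the orthogonal projection onto $\ker\LL$ in the velocity variable, and $f^\perp=f-\Pi f$. On the boundary put $h=f/M$, $\bar h=\sqrt{2\pi}\int f\,(n\cdot v)_+\dd v$ and
\[
\mathcal D(f)=\int_{\partial\Omega}\int_{\R^3}\iota(2-\iota)\,|h-\bar h|^2M\,(n\cdot v)_+\dd v\dd S .
\]

\subsection{An inequality for the transport operator}
We use Ne\v cas's inequality \cite{Nec}, see also \cite[Section 2]{AG}. On a bounded Lipschitz domain of any dimension, for every integer $m$ and every $u\in H^m$,
\begin{equation}\label{necas}
\|u\|_{H^m}\le C\big(\|u\|_{H^{m-1}}+\|\nabla u\|_{H^{m-1}}\big).
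\end{equation}

\begin{lem}\label{lem:obs}
Let $f\in L^\infty(0,1;L^\infty_{w_4})$ solve $D_tf=g$, with $Pf(t)=0$ for all $t$. Then
\[
\int_0^1\|f\|_\HH^2\dd t\le C(\Omega,\iota)\int_0^1\Big(\|f^\perp\|_\HH^2+\|\la v\ra^{-1}g\|_\HH^2+\mathcal D(f)\Big)\dd t .
\]
\end{lem}

\begin{proof}
Otherwise there is a sequence $f_j$ for which the left side is $1$ and the integral on the right tends to $0$.

\step{Step 1. (Compactness)} We have $D_t\Pi f_j=g_j-D_tf_j^\perp$, and $M^{-1}D_t\Pi f_j$ is a cubic polynomial in $v$. Taking moments, we see that its coefficients
\begin{equation}\label{macro}
\partial_ta_j,\qquad\partial_tb_j+\nabla_xa_j,\qquad\partial_tc_j\,\mathrm{Id}+\nabla_x^{\rm sym}b_j,\qquad\nabla_xc_j
\end{equation}
tend to $0$ in $H^{-1}((0,1)\times\Omega)$. Second derivatives in $x$ of a vector field are combinations of first derivatives of its symmetric gradient. Hence $\nabla_x^2b_j\to0$ in $H^{-2}$, and the first two expressions give $\partial_t^2b_j\to0$ in $H^{-2}$. So all third derivatives of $b_j$ in $(t,x)$ tend to $0$ in $H^{-3}$. By \eqref{macro} the same holds for $a_j$ and $c_j$.

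Three applications of \eqref{necas} give $\|u\|_{L^2}\le C(\|u\|_{H^{-1}}+\|\nabla_{t,x}^3u\|_{H^{-3}})$. As $L^2\subset H^{-1}$ is compact, a subsequence of $f_j$ converges in $L^2(0,1;\HH)$. The limit $f=(a+b\cdot v+c|v|^2)M$ has norm $1$. Its coefficients are polynomials in $(t,x)$ for which the expressions \eqref{macro} vanish.

\step{Step 2. (The limit is zero)} Along a further subsequence, $f_j\to f$ in $H^1$ on almost every characteristic segment, so the traces converge almost everywhere. We may also assume $\iota(h_j-\bar h_j)\to0$ almost everywhere on the outgoing boundary. By \eqref{BC}, $f$ satisfies the specular condition, and $f/M$ does not depend on $v$ where $\iota>0$. Thus $b\cdot n=0$ on $\partial\Omega$, while $b=0$ and $c=0$ on $\{\iota>0\}$.

Now $c=c(t)$, and integrating $3c'+\operatorname{div}b=0$ over $\Omega$ gives $c'=0$. Hence $\nabla_x^{\rm sym}b=0$. The field $\partial_tb=-\nabla_xa$ is a divergence-free gradient tangent to $\partial\Omega$, so it vanishes. Thus $a$ and $c$ are constants and $b$ is a fixed rigid motion tangent to $\partial\Omega$. A nonzero rigid motion vanishes at most on a line, so $b=0$ and $c=0$ if $\{\iota>0\}$ has positive area. In all cases $f\in\mathcal IM$. Then $f=Pf=0$, a contradiction.
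\end{proof}

\subsection{Proof of Theorem~\ref{thm:hypo}}
We recall from \cite[Chapter 7]{CIP} that $\la-\LL f,f\ra_\HH\ge c\|f^\perp\|^2_\HH$ and that $K$ is bounded on $\HH$. In particular $\|\la v\ra^{-1}\LL f\|_\HH\le C\|f^\perp\|_\HH$. For $f=S(t)f_0$, Green's formula gives
\[
\frac{\mathrm d}{\mathrm dt}\|f\|_\HH^2+2c\kappa\|f^\perp\|_\HH^2+\mathcal D(f)\le0 .
\]
Lemma~\ref{lem:obs} with $g=\kappa\LL f$ then yields
\[
\|f(1)\|_\HH^2\le C(\kappa+\kappa^{-1})\big(\|f(0)\|_\HH^2-\|f(1)\|_\HH^2\big),
\]
with $C$ independent of $\kappa$. We iterate this inequality. \qed

\section{Gain of integrability in Lipschitz domains}\label{sec:gain}

We measure a function on $\Omega$ by its integrals along the stationary path. For $p\ge1$ let
\[
\|G\|_{(p)}=\Big(\mathbb E\Big[\Big(\int_0^1|G(Z_\sigma)|^p\dd\sigma\Big)^{600}\Big]\Big)^{\frac1{600p}} .
\]
These norms increase with $p$ and obey H\"older's inequality. Moreover $\||G|^q\|_{(p)}=\|G\|_{(pq)}^q$, and stationarity gives
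\begin{equation}\label{compare}
C^{-1}\|G\|_{L^p(\Omega)}\le\|G\|_{(p)}\le C\|G\|_{L^{600p}(\Omega)} .
\end{equation}
The following estimate is the heart of the paper. Its exponents are not optimized.

\begin{prop}\label{prop:gain}
For $G\ge0$ and $1\le q\le p<\infty$ we have $\|\TT_qG\|_{(9p/4)}\le C\|G\|_{(p)}$.
\end{prop}

\subsection{Sets of chords}
For a set $\cE$ of chords we put
\[
h(\cE)=\int_\cE\beta\dd\mu,\qquad\Phi_\cE(x)=\frac1{4\pi}\big|\{\theta:\ch(x,\theta)\in\cE\}\big| .
\]

\begin{lem}\label{lem:level}
We have $\|\Phi_\cE\|_{(9/4)}\le C\,h(\cE)^{2/1125}$.
\end{lem}

\begin{proof}
We may assume $0<h=h(\cE)<1/2$. Put $\delta=h^{1/250}$, so that $\delta^{600}=h^{12/5}$. Since $\Phi_\cE\le1$, it suffices to prove
\begin{equation}\label{level}
\mathbb P\Big(\int_0^1\Phi_\cE(Z_\sigma)\dd\sigma>C\delta\Big)\le Ch^{12/5}.
\end{equation}
By Lemma~\ref{lem:moments}, $\mathbb P(\Lambda>1/\delta)\le C\delta^{600}$. By (L3), the probability of spending a length larger than $\delta$ in $\{d<h^3\}$ is at most $Ch^3/\delta$. We discard these two events.

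\step{Step 1. (Grazing chords)} The map $y\mapsto\theta=(x-y)/|x-y|$ from $\partial\Omega$ to $\Sp$ has Jacobian $|n(y)\cdot\theta|/|x-y|^2$. For $d(x)\ge h^3$ and $s>0$, the area formula and (L3) give
\begin{equation}\label{graze}
\big|\{\theta:\beta(\ch(x,\theta))\le s\}\big|\le s\int_{\partial\Omega}\frac{\dd S(y)}{|x-y|^2}\le Cs\log\frac1h\le\frac{Cs}\delta .
\end{equation}
Let $\mathcal L$ be the set of oriented lines containing a chord of $\cE$ with $\beta>\delta^2$. By \eqref{lines}, its measure satisfies $|\mathcal L|\le h\delta^{-2}$. For $x\in\R^3$ let $\psi(x)$ be the proportion of the lines through $x$ that belong to $\mathcal L$. Then \eqref{graze} gives $\Phi_\cE\le\psi+C\delta$ on $\{d\ge h^3\}$.

\step{Step 2. (Reduction to a set of volume close to $h^2$)} For $g$ bounded with compact support, $4\pi\int\psi g$ is the integral over $\mathcal L$ of the line integrals of $g$. By the Cauchy--Schwarz inequality and polar coordinates,
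\begin{equation}\label{xray}
\Big|\int\psi g\Big|^2\le C|\mathcal L|\iint\frac{g(x)g(y)}{|x-y|^2}\dd x\dd y=C'|\mathcal L|\int\frac{|\hat g(\xi)|^2}{|\xi|}\dd\xi .
\end{equation}
Let $r=h\delta^{-5}$, let $\varphi_r$ be the normalized indicator of $B(0,r)$, and set $\psi_r=\psi*\varphi_r$. We apply \eqref{xray} to $g-g*\varphi_r$ and use $|1-\hat\varphi_r(\xi)|^2\le Cr|\xi|$. By duality $\|\psi-\psi_r\|_{L^2}^2\le Cr|\mathcal L|$. Therefore
\[
B=\{x:d(x)\ge h^3,\ \psi-\psi_r>\delta\}\qquad\text{satisfies}\qquad|B|\le Ch^2\delta^{-9}.
\]

The smooth part $\psi_r$ is small along every remaining path. Let $\mathfrak m$ be the arc-length measure of $Z$ on $[0,1]$. The path splits into at most $1+2\Lambda$ arcs, on each of which $\Theta$ stays within $1/2$ of its initial value. Such an arc has length at most $4s$ in any ball of radius $s$. Hence $\mathfrak m(B(x,s))\le Cs/\delta$. Applying \eqref{xray} to $g=\mathfrak m*\varphi_r$, we get
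\[
\Big(\int\psi_r\dd\mathfrak m\Big)^2\le C|\mathcal L|\iint\frac{\mathfrak m(\mathrm dx)\,\mathfrak m(\mathrm dy)}{(r+|x-y|)^2}\le\frac{C|\mathcal L|}{\delta r}\le C\delta^2 .
\]
It remains to bound the probability of spending a length larger than $2\delta$ in $B$.

\step{Step 3. (Length spent in $B$)} Consider first the chords with $\beta\le h^{1/2}$. By stationarity and \eqref{graze}, the expected length spent in $B$ along them is at most $C|B|h^{1/2}/\delta$. This length exceeds $\delta$ with probability at most $Ch^{5/2}\delta^{-11}$.

The path visits at most $m=1+\delta^{-1}h^{-1/2}$ other chords, because $\Lambda\le1/\delta$. Let $\ell(\ch)$ be the length of $\ch\cap B$. If these chords contribute more than $\delta$, then the sum of $\ell(\ch)^4$ over the visited chords is at least $\delta^4/m^3$. Every set $I\subset\R$ satisfies $|I|^4\le C\iint_{I\times I}|s-s'|^2\dd s\dd s'$. By \eqref{lines} and polar coordinates we obtain Drury's bound
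\[
\int\ell^4\dd\mu\le C\int\Ind_B(z+s\theta)\Ind_B(z+s'\theta)|s-s'|^2\dd s\dd s'\dd z\dd\theta=2C|B|^2 .
\]
The law of the initial chord is at most $C\mu$, and \eqref{campbell} covers the others. So the expected sum of $\ell^4$ is at most $C|B|^2$, and the probability in question is at most
\[
Cm^3\delta^{-4}|B|^2\le Ch^{5/2}\delta^{-25}=Ch^{12/5}.
\]
This proves \eqref{level}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:gain}}
By Jensen's inequality $\TT_qG\le\TT_pG$. Replacing $G$ by $G^p$, we may therefore assume $p=q=1$ and $\|G\|_{(1)}=1$. Stationarity and Minkowski's inequality give $\|Y_G\|_{L^{600}(\mathbb P)}\le\sum_{j\ge0}(1+j)^{-2}\le2$.

Let $\phi(\ch)$ be the expectation of $Y_G$ for the path started at the origin of $\ch$ in its direction. If $\sigma_i\le1$, the value of $Y_G$ on the path shifted by $\sigma_i$ is at most $4Y_G$. By \eqref{campbell}, the Markov property, Jensen's inequality and Lemma~\ref{lem:moments},
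\begin{equation}\label{trace}
\int\phi^{599}\beta\dd\mu=C\,\mathbb E\sum_{\sigma_i\le1}\beta(\ch_i)\phi(\ch_i)^{599}\le C\,\mathbb E\big[\Lambda Y_G^{599}\big]\le C .
\end{equation}
Hence $h(\{\phi>s\})\le C(1+s)^{-599}$. Also $E_{x,\theta}Y_G\le(1+\operatorname{diam}\Omega)^2\phi(\ch(x,\theta))$, so that $\TT G\le C\int_0^\infty\Phi_{\{\phi>s\}}\dd s$. Lemma~\ref{lem:level} gives
\[
\|\TT G\|_{(9/4)}\le C\int_0^\infty(1+s)^{-1198/1125}\dd s<\infty ,
\]
which ends the proof. \qed

\section{A priori estimates for strongly confining weights}\label{sec:apriori}

Fix a strongly confining weight $w=w_k$. In the spirit of \cite{DL}, we truncate the equation in a way that keeps positivity and the conservation laws. For $N\ge1$ consider
\begin{equation}\label{trunc}
D_tF=\kappa\chi\,Q(F,F),\qquad\chi(t,x)=\min\big(1,N/|f|_{k-1,14}\big),\qquad f=F-M .
\end{equation}
For $T<\infty$ and $f\in L^\infty(0,T;L^\infty_w)$ we put $\eta_0=\|f_0\|_{L^\infty_w}$ and
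\[
\rho(t,x)=|f|_{k,14},\qquad R_p(x)=\sup_{t\le T}e^{\lambda t}|f|_{k,p},\qquad R=R_{28},\qquad\mathfrak a=\|R\|_{(112)} .
\]

\begin{prop}\label{prop:apriori}
Assume $Pf_0=0$. The constants below do not depend on $T$ or $N$.
\begin{enumerate}[leftmargin=*,label={\rm(\roman*)}]
\item If $F\ge0$ solves \eqref{trunc}, $\eta_0\le1$ and $\mathfrak a\le1$, then
\[
\mathfrak a\le C(\eta_0+\mathfrak a^2),\qquad\|R_p\|_{L^p(\Omega)}\le C_p(\eta_0+\mathfrak a)\quad\text{for all }p<\infty .
\]
\item If $f=S(t)f_0$, then $\mathfrak a\le C\eta_0$ and $R\le C_1(\eta_0+\TT_{28}R)$, where $C_1$ depends only on $w$, $\kappa$ and the cone in {\rm(L1)}.
\end{enumerate}
\end{prop}

In case (i), $f$ satisfies \eqref{FK} with $A=\kappa\chi\nu[F]\ge0$ and $g=\kappa\chi\Gamma(f)$. Lemma~\ref{lem:Q} gives $w|g|\le C(\rho+\rho^2)$. We write $\rho_s=\rho(t-s,X_s)$.

\subsection{Polynomial growth of all norms}
Let
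\[
\Xi_t=\Big(W_t^2+\int_0^tW_s^2\dd s\Big)^{1/2},\qquad J_t=\eta_0+\Big(\int_0^t(\rho_s+\rho_s^2)^2\dd s\Big)^{1/2}.
\]
If $y$ is replaced by $1$ and the data by their absolute values, the bracket in \eqref{FK} is at most $C\Xi_tJ_t$. By \eqref{Wmom} and the Cauchy--Schwarz inequality, any random variable $Y$ satisfies
\begin{equation}\label{CS}
\big\|E_{x,v}[\Xi_tY]\big\|_{L^q(\varpi)}\le C(1+t)\|Y\|_{x,q},\qquad q\ge2 .
\end{equation}

\begin{lem}\label{lem:rough}
In case {\rm(i)}, for every $p<\infty$ there are $\alpha=\alpha(p)$ and a function $H$ with $\|H\|_{(p)}\le C_p$ such that $\|J_t\|_{x,p}\le(1+t)^\alpha H(x)$ for $t\le T$.
\end{lem}

\begin{proof}
Suppose that $\rho\le(1+t)^\alpha H$ with $\|H\|_{(p)}\le C$. This holds for $p=112$, $\alpha=0$ and $H=R$. H\"older's inequality in $s$ and Lemma~\ref{lem:speed} give
\begin{equation}\label{Jbound}
\|J_t\|_{x,p/2}\le(1+t)^{2\alpha+1}H',\qquad H'=C\big(1+\TT_{p/2}(H+H^2)\big).
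\end{equation}
By Proposition~\ref{prop:gain}, $\|H'\|_{(9p/8)}\le C$. Since $y\le1$, \eqref{CS} gives $\rho\le C(1+t)^{2\alpha+2}H'$. This is our hypothesis with $9p/8$ in place of $p$, and we iterate.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:apriori}}
Put $\gamma=\kappa\nu_0/4$, so that $2\lambda\le\gamma$. The first three steps prove (i).

\step{Step 1. (Damping up to a quadratic error)} Where $\rho$ is below a small constant, $\chi=1$ and $|\nu[f]|\le\nu/2$, so $A\ge2\gamma$. Elsewhere $A\ge0$. Hence $(2\gamma-A)_+\le C\rho^2$. For $s\le t$ it follows that
\[
y_s=e^{-2\gamma s}+\int_0^se^{-2\gamma s'}(2\gamma-A_{s'})\frac{y_s}{y_{s'}}\dd s'\le e^{-2\gamma s}+CI_t,\qquad I_t=\int_0^te^{-2\gamma s}\rho_s^2\dd s .
\]
Inserting this in \eqref{FK}, we find
\begin{equation}\label{point}
w|f|\le CE_{x,v}\Big[e^{-2\gamma t}W_t\eta_0+\int_0^te^{-2\gamma s}W_s(\rho_s+\rho_s^2)\dd s+\Xi_tI_tJ_t\Big].
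\end{equation}
Let $p\ge112$ and $q=p/4$, and take $\alpha$ and $H$ from Lemma~\ref{lem:rough} with exponent $90p$. We have $I_t\le e^{-2\lambda t}\int_0^\infty e^{-\gamma s}R(X_s)^2\dd s$. By \eqref{CS} and Lemma~\ref{lem:speed}, the $L^q(\varpi)$ norm of the last term of \eqref{point} is at most
\[
C(1+t)\|I_t\|_{x,2q}\|J_t\|_{x,2q}\le C(1+t)^{\alpha+1}e^{-2\lambda t}\,H\,\TT_{2q}(R^2).
\]
In the middle term we remove $W_s$ by the Cauchy--Schwarz inequality and \eqref{Wmom}. Multiplying by $e^{\lambda t}$ and setting $G=e^{\lambda t}\rho\,\Ind_{0<t<T}\le R$, we obtain
\begin{equation}\label{Rq}
R_q\le C\big(\eta_0+\Sigma_q+(1+H)\TT_{2q}(R^2)\big),\qquad\Sigma_q^q=\sup_t\mathbf E_x\int_0^\infty e^{-\gamma s}G(t-s,X_s)^q\dd s .
\end{equation}
Note that $\Sigma_q\le C\TT_qR$. Since $\frac9{10p}=\frac1{90p}+\frac8{9p}$, Proposition~\ref{prop:gain} gives
\begin{equation}\label{quad}
\|(1+H)\TT_{2q}(R^2)\|_{(10p/9)}\le C\|\TT_{p/2}(R^2)\|_{(9p/8)}\le C\|R\|_{(p)}^2 .
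\end{equation}
Thus $\|R_{p/4}\|_{(10p/9)}\le C_p(\eta_0+\|R\|_{(p)}+\|R\|_{(p)}^2)$. As $R\le R_{p/4}$, induction from $p=112$ and \eqref{compare} prove the second bound of (i).

\step{Step 2. ($L^2$ estimate)} We have $D_tf=\kappa\LL f+\tilde g$ with $\tilde g=\kappa(\chi-1)\LL f+\kappa\chi Q(f,f)$. The source $\tilde g$ is bounded in $L^\infty_{w_4}$ and $P\tilde g=0$. Since $1-\chi\le\rho$, Lemma~\ref{lem:Q} gives $|\tilde g|\le C\rho(\la v\ra|f|+\rho/w)$. Hence $\|\tilde g(t)\|_\HH\le C\|\rho(t)\|_{L^4}^2\le Ce^{-2\lambda t}\mathfrak a^2$. By Duhamel's formula and Theorem~\ref{thm:hypo},
\begin{equation}\label{b}
\mathfrak b:=\|e^{\lambda t}f\|_{L^2(0,T;\HH)}\le C(\eta_0+\mathfrak a^2).
\end{equation}

\step{Step 3. (Absorption of the linear term)} Assume $\mathfrak a>0$ and let $\delta>0$. Removing large velocities and interpolating on a ball, we have $|f|_{k,14}\le\delta|f|_{k,28}+C_\delta\|M^{-1/2}f\|_{L^2_v}$. Let $\cA\subset(0,T)\times\Omega$ be the set where $C_\delta e^{\lambda t}\|M^{-1/2}f\|_{L^2_v}>\delta\mathfrak a$. Then
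\[
G\le\delta(R+\mathfrak a)+R\,\Ind_\cA,\qquad|\cA|\le C_\delta'\,\mathfrak b^2/\mathfrak a^2 .
\]
The Cauchy--Schwarz inequality gives $\Sigma_{28}\le C\delta(\TT_{28}R+\mathfrak a)+C(\TT_{56}R)\,\cS_\cA^{1/56}$. We use \eqref{Rq}, \eqref{quad} and Proposition~\ref{prop:gain} with $p=112$, and find
\[
\mathfrak a\le C(\eta_0+\mathfrak a^2)+C\big(\delta+\|\cS_\cA^{1/56}\|_{(224)}\big)\mathfrak a .
\]
Fix $\delta$ with $C\delta\le1/4$. By Lemma~\ref{lem:time} and \eqref{compare}, there is $c>0$ such that the last term is at most $\mathfrak a/2$ whenever $\mathfrak b\le c\,\mathfrak a$. In that case we absorb it. Otherwise $\mathfrak a\le\mathfrak b/c$, and we use \eqref{b}. This proves (i).

\step{Step 4. (The linear equation)} Here $A=\kappa\nu\ge2\gamma$ and $g=\kappa Kf$. So \eqref{point}, \eqref{Rq} and \eqref{b} hold without their quadratic terms, and Step 3 gives $\mathfrak a\le C\eta_0$. The pointwise bound in (ii) is \eqref{Rq} with $q=28$. Its constant comes only from $\gamma$, \eqref{Wmom} and Lemmas~\ref{lem:speed} and~\ref{lem:Q}. \qed

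\section{Proof of Theorem~\ref{thm1}}\label{sec:proof1}

\subsection{Differences of solutions}
Let $f$ and $f'$ be given by \eqref{FK} with the same initial datum and with coefficients $(A,g)$ and $(A',g')$, where $A,A'\ge0$. Assume
\begin{equation}\label{Delta}
|A-A'|+w|g-g'|\le C\la v\ra\Delta(t,x).
\end{equation}
Assume also that the undamped bracket in \eqref{FK} for $f$, with absolute values, is at most $C\Xi_tJ_t$. We have $|y_s-y_s'|\le\int_0^t|A_{s'}-A'_{s'}|\dd s'$. Subtracting the two formulas and dividing by $\la v\ra$ gives, for $t\le T$,
\begin{equation}\label{diff}
w_{k-1}|f-f'|\le C_TE_{x,v}\Big[\Xi_t(1+J_t)\Big(\int_0^tb_s^2\,\Delta(t-s,X_s)^2\dd s\Big)^{1/2}\Big],\qquad b_s=\frac{\la V_s\ra}{\la v\ra}.
\end{equation}
By \eqref{Vmom}, all moments of $b_s$ are bounded for $s\le T$.

\subsection{The truncated equation}
Start from $F^0=M$ and define $F^{j+1}\ge0$, with datum $F_0$, by
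\[
D_tF^{j+1}+\kappa\chi^j\nu[F^j]F^{j+1}=\kappa\chi^jQ^+(F^j,F^j),
\]
where $\chi^j$ is the truncation factor of $F^j$. By Lemma~\ref{lem:Q}, the source has $L^\infty_{w_{k-1}}$ norm at most $C_N(1+\|F^j\|_{L^\infty_{w_{k-1}}})$. So \eqref{FK} and Gr\"onwall's lemma bound the sequence in $L^\infty(0,T;L^\infty_{w_{k-1}})$. The estimate with $w_{k+1}$ in Lemma~\ref{lem:Q}, used with $k-1$ in place of $k$, then bounds it in $L^\infty(0,T;L^\infty_w)$.

The factor $\chi$ is a Lipschitz function of $|f|_{k-1,14}$. Hence \eqref{diff} applies to $F^{j+1}-F^j$, with a constant $J_t$ and $\Delta(t)=\|(F^j-F^{j-1})(t)\|_{L^\infty_{w_{k-1}}}$. This gives
\[
\|(F^{j+1}-F^j)(t)\|^2_{L^\infty_{w_{k-1}}}\le C_{N,T}\int_0^t\|(F^j-F^{j-1})(s)\|^2_{L^\infty_{w_{k-1}}}\dd s .
\]
The sequence therefore converges to a global solution $F_N\ge0$ of \eqref{trunc}, bounded in $L^\infty_w$ on bounded time intervals. The same estimate, with an additional initial term, shows that it depends continuously on the datum in $L^\infty(0,T;L^\infty_{w_{k-1}})$.

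Apply this to the nonnegative data $M+\vartheta f_0$, $\vartheta\in[0,1]$. Large velocities contribute uniformly little to $|f|_{k,28}$, so $\mathfrak a$ is a continuous function of $\vartheta$. It vanishes at $\vartheta=0$. If $\eta_0\le\eta$ with $\eta$ small, Proposition~\ref{prop:apriori}(i) and continuity give $\mathfrak a\le C\eta_0$ at $\vartheta=1$. Hence
\begin{equation}\label{unif}
\|R_p\|_{L^p(\Omega)}\le C_p\eta_0\qquad\text{for all $p<\infty$, uniformly in $N$ and $T$.}
\end{equation}

\subsection{Convergence and uniqueness}
Let $M+f$ and $M+f'$ be nonnegative solutions of \eqref{trunc} with the same datum and levels $N\le N'\le\infty$. The level $\infty$ stands for the Boltzmann equation itself. Assume that
\[
\bar R=1+\sup_{t\le T}\big(|f|_{k,14}+|f'|_{k,14}\big)
\]
belongs to $L^p(\Omega)$ for all $p<\infty$. Since $|\chi-\chi'|\le\bar R/N$, Lemma~\ref{lem:Q} gives \eqref{Delta} with $\Delta=\bar R\,|f-f'|_{k-1,14}+\bar R^3/N$. As in \eqref{Jbound}, $\|1+J_t\|_{x,42}\le H(x)$ for $t\le T$, where every norm $\|H\|_{(p)}$ is controlled by the Lebesgue norms of $\bar R$.

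For $\ell>0$ put $D(x)=\sup_{t\le T}e^{-\ell t}|f-f'|_{k-1,14}$ and $G=\bar RD+\bar R^3/N$. Then
\[
e^{-\ell t}\Big(\int_0^tb_s^2\Delta(t-s,X_s)^2\dd s\Big)^{1/2}\le\Big(\int_0^Te^{-4\ell s}b_s^4\dd s\Big)^{1/4}\Big(\int_0^TG(X_s)^4\dd s\Big)^{1/4}.
\]
We combine \eqref{diff}, \eqref{CS}, H\"older's inequality with three exponents equal to $42$, and Lemma~\ref{lem:speed}. The result is $D\le C\ell^{-1/4}H\,\TT_{42}G$. By Proposition~\ref{prop:gain},
\[
\|D\|_{(84)}\le C\ell^{-1/4}\|H\|_{(756)}\|\TT_{42}G\|_{(189/2)}\le C\ell^{-1/4}\|G\|_{(42)}\le C\ell^{-1/4}\big(\|D\|_{(84)}+1/N\big).
\]
Choosing $\ell$ large, we get $\|D\|_{(84)}\le C/N$. For $N=\infty$ this is the uniqueness statement.

By \eqref{unif} the constant is uniform along the sequence $F_N$, which is thus a Cauchy sequence for this norm. By Lemma~\ref{lem:Q}, the truncated gain and loss terms converge in $L^1((0,T)\times\OO)$ to those of the limit. The limit is therefore a nonnegative mild solution, and \eqref{decay1} follows from \eqref{unif} and Fatou's lemma.

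It remains to bound the traces. At an outgoing boundary point, \eqref{FK} gives $w|f|\le C_T(1+E_{x,v}\int_0^T\bar R^4(X_s)\dd s)$. By Lemma~\ref{lem:speed}, the outgoing flux of $|f|$ is then at most $C_T\int(1+\phi)\dd\mu$, where $\phi$ is the function in \eqref{trace} associated with $\bar R^4$. This is finite by \eqref{trace} and H\"older's inequality. The incoming flux is controlled by \eqref{BC}. \qed

\section{Weighted $L^\infty$ control in regular domains}\label{sec:Linfty}

We now pass to the endpoint for the linear equation.

\begin{prop}\label{prop:Linfty}
Assume one of {\rm(G1)--(G4)} and let $w$ be strongly confining. If $Pf_0=0$, then $\|S(t)f_0\|_{L^\infty_w}\le Ce^{-\lambda t}\|f_0\|_{L^\infty_w}$.
\end{prop}

In this section $\Omega$ is piecewise $C^2$. We call \emph{mirrors} the surfaces in that definition, and \emph{regular} the boundary points outside its exceptional set. A \emph{specular path} is one whose reflections are all specular. All paths are stopped at a non-regular point, at a tangency, or when reflections accumulate. For almost every starting point this has probability zero. Let $\mathsf n_L$ be the number of reflections with $\sigma_i\le L$, and let $\mathbf P_x$ be the probability associated with $\mathbf E_x$.

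\subsection{Beams}
Fix $y\in\bar\Omega$. A \emph{beam} from $y$ is a $C^1$ family of parametrized lines $z(\theta)+\sigma u(\theta)$, with $|u|=1$ and $\theta$ in an open subset of $\Sp$, built as follows. The first beam is $y+\sigma\theta$. Given a beam and a mirror, the set of $(\theta,\sigma)$ at which they meet transversally is covered by countably many $C^1$ graphs $\sigma=s(\theta)$ contained in it. On each graph we reflect the lines, keeping the parameter $\sigma$ continuous, and obtain a new beam. This produces countably many beams.

\begin{lem}\label{lem:beam}
For every beam, $\mathsf A=\mathrm dz$ and $\mathsf B=\mathrm du$ take values in $u^\perp$, the matrix $\mathsf A^T\mathsf B$ is symmetric, and $\ker\mathsf A\cap\ker\mathsf B=\{0\}$. The Jacobian of $(\theta,\sigma)\mapsto z+\sigma u$ is nonzero almost everywhere.
\end{lem}

\begin{proof}
The identity $u\cdot\mathrm dz=0$ is the theorem of Malus and Dupin. We prove it by induction, together with the claim on kernels. Let $p=z+su=z'+su'$ be the point of reflection. Since $\mathrm dp$ is tangent to the mirror, $u\cdot\mathrm dp=u'\cdot\mathrm dp$, which means $u'\cdot\mathrm dz'=u\cdot\mathrm dz=0$. Suppose that $\mathrm dz'$ and $\mathrm du'$ vanish on a vector. On that vector $\mathrm dp=u'\mathrm ds$ is tangent, so $\mathrm ds$ and $\mathrm dp$ vanish, and then so do $\mathrm du$ and $\mathrm dz$.

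The exterior derivative of $u\cdot\mathrm dz=0$, in the sense of distributions, gives the symmetry of $\mathsf A^T\mathsf B$. Hence $|(\mathsf A+i\mathsf B)\xi|^2=|\mathsf A\xi|^2+|\mathsf B\xi|^2$ for complex $\xi$. The Jacobian $\det(\mathsf A+\sigma\mathsf B)$ is thus a polynomial in $\sigma$ which does not vanish at $\sigma=i$.
\end{proof}

\subsection{Regularizing effect of two collisions}

\begin{lem}\label{lem:UI}
Let $\delta\in(0,1)$ and $L=1/\delta$. Assume that $\sup_x\mathbf P_x(\mathsf n_L>m)\le\delta$ for some $m$. Then $\|\TT^2\Ind_B\|_{L^\infty}\le7\delta$ for all $B\subset\Omega$ of small enough measure.
\end{lem}

\begin{proof}
We have $\TT\Ind_B(x)\le2\delta+\pi_x(B)$, where $\pi_x(B)=\int_0^L\mathbf P_x(Z_\sigma\in B,\ \mathsf n_\sigma\le m)\dd\sigma$. We write $\mathcal N_r$ for the open $r$-neighbourhood of a set $\mathcal N$.

\step{Step 1. (Compact null sets are avoided)} We claim that $\sup_x\pi_x(\mathcal N_r)\to0$ as $r\to0$ if $\mathcal N$ is compact and null. Let $\mathcal Z(y,r)$ be the set of $(\theta,\sigma)\in\Sp\times[0,L]$ for which the specular path from $(y,\theta)$ is in $\mathcal N_r$ at length $\sigma$, after at most $m$ reflections. Summing over the index of the last diffusive reflection, we get $\pi_x(\mathcal N_r)\le(m+1)\sup_{y\in\bar\Omega}|\mathcal Z(y,r)|$.

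If the claim fails, there are $y_j\to y$ and $r_j\to0$ such that a set of $(\theta,\sigma)$ of positive measure lies in infinitely many $\mathcal Z(y_j,r_j)$. Fix such a pair. Along a subsequence the paths use the same sequence of mirrors, and their reflection points and directions converge. A reflection that becomes tangential does not change the limiting direction, so it can be omitted. Therefore $z(\theta)+\sigma u(\theta)\in\mathcal N$ for some beam from $y$. By Lemma~\ref{lem:beam} such pairs form a null set, a contradiction.

\step{Step 2. (Spreading away from a compact null set)} Fix a word $\alpha\in\{\mathrm S,\mathrm D\}^m$. To $x$ and $\xi=(\theta_0,\dots,\theta_m,\sigma)\in(\Sp)^{m+1}\times(0,L)$ we associate a path issued from $(x,\theta_0)$. Its $i$-th reflection is specular if $\alpha_i=\mathrm S$. Otherwise it leaves in whichever of the directions $\pm\theta_i$ points inward. We stop it at length $\sigma$, or at its $(m+1)$-th contact with $\partial\Omega$ if that comes first. In the former case we call the endpoint $\Psi_\alpha(x,\xi)$. Then
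\[
\pi_x(B)\le\sum_\alpha\big|\{\xi:\Psi_\alpha(x,\xi)\in B\}\big| .
\]
Let $\mathcal U_\alpha$ be the set of $(x,\xi)$, $x\in\Omega$, with two properties. First, all contacts are at regular points, with transversal incoming and outgoing directions. Second, either the path stops strictly before length $\sigma$, or $\Psi_\alpha\in\Omega$ and $\mathrm d_\xi\Psi_\alpha$ is onto. This set is open, and $\Psi_\alpha$ is $C^1$ on the open and closed part of it where it is defined.

Moreover $\mathcal U_\alpha$ has full measure. Indeed, the law of each successive chord is absolutely continuous with respect to $\mu$. For the rank condition we apply Lemma~\ref{lem:beam} at the last point where a new direction was chosen. The function $e(x)=\sum_\alpha|\{\xi:(x,\xi)\notin\mathcal U_\alpha\}|$ is thus upper semicontinuous on $\bar\Omega$ and zero almost everywhere. So $\mathcal N=\{e\ge\delta\}$ is compact and null.

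Let $x_0\in\bar\Omega\setminus\mathcal N$. Choose compact subsets of the slices of the $\mathcal U_\alpha$ at $x_0$ whose complements have total measure less than $\delta$. On them $\Psi_\alpha(x,\cdot)$ is a submersion where defined, uniformly for $x$ near $x_0$. Hence $\pi_x(B)\le\delta+C(x_0)|B|$ near $x_0$. By compactness, $\pi_x(B)\le\delta+C_r|B|$ outside $\mathcal N_r$.

\step{Step 3. (Conclusion)} We have shown $\TT\Ind_B\le\Ind_{\mathcal N_r}+3\delta+C_r|B|$. By Step 1 we can fix $r$ so that $\TT\Ind_{\mathcal N_r}\le3\delta$. Then $\TT^2\Ind_B\le6\delta+C_r|B|$.
\end{proof}

\subsection{The number of reflections}
Let $q_m(L)$ be the supremum over $y\in\bar\Omega$ of the measure of the set of $\theta$ for which the specular path from $(y,\theta)$ has more than $m$ reflections within length $L$. Cutting the random path at its diffusive reflections gives
\begin{equation}\label{count}
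\mathbf P_x\big(\mathsf n_L>(j+1)m\big)\le\mathbf P_x(\mathsf d_L>j)+(j+1)\,q_m(L).
\end{equation}

\begin{lem}\label{lem:type}
Under {\rm(G2)} or {\rm(G3)}, $q_m(L)\to0$ as $m\to\infty$ for every $L$.
\end{lem}

Step 2 below is a version of a fact from the propagation of singularities \cite{MS}. Without some assumption reflections can accumulate \cite{Hal}.

\begin{proof}
Assume (G2) in the first three steps, and fix $y\in\bar\Omega$.

\step{Step 1. (Contacts of order at least three are negligible)} For a beam from $y$ put $\phi(\theta,\sigma)=d(z+\sigma u)$. For $3\le j\le l$, the zeros of order $j$ in $\sigma$ lie on countably many $C^1$ graphs $\sigma=s(\theta)$, defined by $\partial_\sigma^{j-1}\phi=0$. Suppose that on one graph they occur for a set of $\theta$ of positive measure. At a density point of that set, the differentials of $\phi(\theta,s(\theta))$ and $\partial_\sigma\phi(\theta,s(\theta))$ vanish. Since $\partial_\sigma\phi=\partial_\sigma^2\phi=0$ there, the map $\mathsf J=\mathsf A+s\mathsf B$ satisfies
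\[
\nabla d\cdot\mathsf J\xi=0,\qquad\nabla d\cdot\mathsf B\xi+\nabla^2d(u,\mathsf J\xi)=0\qquad\text{for all }\xi .
\]
So $\mathsf J$ takes values in the line $\ell$ spanned by $u\times\nabla d$, and $\mathsf J\xi=0$ for some $\xi\ne0$. For every such $\xi$, the vector $\mathsf B\xi$ lies in $\ell$, and it is nonzero by Lemma~\ref{lem:beam}. By symmetry $\mathsf B\xi\cdot\mathsf J\xi'=\mathsf J\xi\cdot\mathsf B\xi'=0$ for all $\xi'$, whence $\mathsf J=0$. But then $\mathsf B$ maps a plane injectively into $\ell$, which is absurd.

For almost every $\theta$ we can now follow a \emph{ray} from $(y,\theta)$. At a transversal contact it is reflected, at once if $y\in\partial\Omega$ and $\theta$ points outward. At a tangential contact necessarily $\nabla^2d(u,u)>0$, and the ray goes straight on inside $\Omega$.

\step{Step 2. (Contacts of a ray do not accumulate)} Suppose they first accumulate at a finite length. Parametrize the ray backwards from there as $x(t)$, $t\ge0$. The total turning is finite by (L2), as in Lemma~\ref{lem:moments}, so $x'(0+)$ exists. Put $z(t)=d(x(t))\ge0$. Between contacts $z''=a:=\nabla^2d(x)(x',x')$.

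The function $|z'|$ is continuous and vanishes between any two contacts. Hence $z'(0+)=0$ and $|z'(t)|\le\int_0^t|a|$. The jumps of $z'$ are positive and equal in size to those of $x'$, so their sum over $(0,t)$ is at most $2\int_0^t|a|$. With $x_0(t)=x(0)+tx'(0+)$ we get
\[
|x-x_0|+|x'-x_0'|\le C\int_0^t|a| .
\]
Let $j\in[2,l]$ be the order of the zero of $d\circ x_0$ at $0$. Then $(d\circ x_0)''=bt^{j-2}+O(t^{j-1})$ with $b\ne0$. Gr\"onwall's lemma gives $\int_0^t|a|=O(t^{j-1})$, and therefore $a=bt^{j-2}+O(t^{j-1})$.

Between contacts $a'=\nabla^3d(x)(x',x',x')$. This is bounded. If $j\ge3$ then $d\in C^4$, and $a'=(d\circ x_0)'''+O(t^{j-1})$. In both cases $a'/a=(j-2)/t+O(1)$.

If $b>0$, then $z\ge0$ is strictly convex between two of its zeros, which is impossible. If $b<0$, consider $\mathsf e=\frac12z'^2-az\ge0$. It is continuous at contacts, and
\[
\mathsf e'=\frac{a'}a\,(-az)\le\Big(\frac{j-2}t+C\Big)\mathsf e .
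\]
So $t^{2-j}e^{-Ct}\mathsf e$ is nonincreasing. It tends to $0$ as $t\to0$, because $\mathsf e=O(t^{2j-2})$. Thus $\mathsf e=0$ and $z=0$ near $0$, again a contradiction.

\step{Step 3. (Nearby paths)} For almost every $\theta$ the ray has finitely many contacts within length $L+1$. A specular path that arrives close to the ray at one of them is reflected at most once nearby, and remains close to the ray. This is clear at a transversal contact. At a tangential one, a first reflection changes the direction only slightly. After it, $d$ is increasing and convex along the path while it stays near the contact point.

Hence, if $y_i\to y$, the number of reflections from $(y_i,\theta)$ within length $L$ is bounded for large $i$, for almost every $\theta$. Fatou's lemma and the compactness of $\bar\Omega$ give $q_m(L)\to0$.

\step{Step 4. (Cylinders)} The same proof works in the plane, where Step 1 gives directly the contradiction $\mathsf J=\mathsf B=0$. Under (G3), a specular path projects onto a specular path of the cross-section. Its number of reflections on the bases within length $L$ is bounded. The claim follows.
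\end{proof}

\subsection{Proof of Proposition~\ref{prop:Linfty}}
Let $f=S(t)f_0$ on $(0,T)$ and $G=R^{28}$, a bounded function. Proposition~\ref{prop:apriori}(ii), with its pointwise bound used twice, gives
\[
\|G\|_{L^1}\le C\eta_0^{28},\qquad G\le C_*\big(\eta_0^{28}+\TT^2G\big),
\]
where $C_*\ge1$ depends only on $w$, $\kappa$ and the cone. Put $\delta=1/(14C_*)$ and suppose that the hypothesis of Lemma~\ref{lem:UI} holds. We apply that lemma to $B=\{G>s\|G\|_{L^1}\}$, which has measure at most $1/s$, with $s$ large. It gives
\[
\TT^2G\le s\|G\|_{L^1}+\frac{\|G\|_{L^\infty}}{2C_*}.
\]
Hence $\|R\|_{L^\infty}\le C\eta_0$ uniformly in $T$. The proposition then follows from \eqref{FK}, \eqref{Wmom} and Lemma~\ref{lem:Q}.

It remains to check the hypothesis. Under (G2) or (G3) it follows from \eqref{count} and Lemmas~\ref{lem:moments} and~\ref{lem:type}. Under (G1) each reflection is diffusive with conditional probability at least $\iota_0$, so $\iota_0\mathbf E_x\mathsf n_L\le\mathbf E_x\mathsf d_L\le C_L$.

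Under (G4) we first stretch the domain, as in \cite{GJZ,Med}. The function $f(\eps t,\eps x,v)$ solves the linear equation with $\kappa=1$ in $\eps^{-1}\Omega$. For $\eps\le1$ these domains satisfy (L1) with a common cone. So $C_*$, $\delta$ and $L=1/\delta$ can be taken independent of $\eps$ and $\iota$. In any ball of radius $2L$ the boundary is empty, or is a graph of slope $O(\eps L)$ over a plane. A specular path from the centre whose angle with that plane exceeds $C\eps L$ has at most one reflection within length $L$. Thus $q_1(L)\le C\eps L$. We choose $j$ large and then $\eps_0$ small in \eqref{count}. \qed

\section{Proof of Theorem~\ref{thm2}}\label{sec:proof2}

Fix an admissible weight $\omega$ and a strongly confining weight $w$ with $\omega\le Cw$. For $\lambda'\in\{0,\lambda/2\}$ we put $[[g]]=\sup_te^{\lambda't}\|g(t)\|_{L^\infty_\omega}$.

\subsection{Estimates on the collision operator}
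The next bounds are of the type proved in \cite{GMM}. We include a proof to identify the threshold $q>6$.

\begin{lem}\label{lem:weights}
We have $\|\nu^{-1}Q^+(f,g)\|_{L^\infty_\omega}\le C\|f\|_{L^\infty_\omega}\|g\|_{L^\infty_\omega}$, the same bound for $Q$, and
\[
\limsup_{|v|\to\infty}\ \frac\omega\nu\Big(2Q^+(M,\omega^{-1})+M\nu[\omega^{-1}]\Big)<1 .
\]
\end{lem}

\begin{proof}
The loss terms are immediate, and Lemma~\ref{lem:Q} covers the strongly confining weights. For the other weights we use \eqref{carleman} and write $\Psi(b)=\la b\ra^2\psi(b)/\omega(b)$. Then $\psi=2\pi/(q-2)$ for polynomial weights, while $\psi(b)\to0$ as $|b|\to\infty$ for exponential ones.

For Gaussian weights $Q^+(\omega^{-1},\omega^{-1})=\omega^{-1}\nu[\omega^{-1}]$. In the two remaining cases we may, by symmetry, restrict Carleman's integral to $|u|\le|u'|$. This replaces $b$ by $b'=\max(|b|,|u|)$. From $|v|^2\le|u|^2+b'^2$ we get $\omega(v)\le C\omega(b')\omega(u)^{s/2}$, with $s=0$ in the polynomial case. Hence
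\[
\omega\,Q^+(\omega^{-1},\omega^{-1})\le C\la v\ra^2\int\frac{\la u\ra^2\omega(u)^{s/2-1}}{|u-v|}\dd u\le C\la v\ra .
\]

For the limit we write
\[
\frac{\omega(v)}{|v|}Q^+(M,\omega^{-1})=2\int M(u)\,\frac{\omega(v)}{\omega(b)}\,\frac{\la b\ra^2\psi(b)}{|v|\,|u-v|}\dd u .
\]
Here $|v|^2-|u|^2\le b^2\le|v|^2$ and $\omega(v)\le\omega(b)\omega(u)$. The region $|u|>|v|/2$ is negligible as $|v|\to\infty$, and dominated convergence applies to the rest. The limit is $4\pi/(q-2)$ for polynomial weights and $0$ otherwise. Since $\nu\sim2\pi|v|$, the limit in the statement is $4/(q-2)$ or $0$.
\end{proof}

\subsection{Dissipative equation}
Let $\mathcal Gg$ be the solution of $D_tf+\kappa\nu f=\kappa g$ with zero initial datum.

\begin{lem}\label{lem:resolvent}
We have $[[\mathcal Gg]]\le C[[g/\nu]]$, and $[[\mathcal G(\Ind_{|v|>V}g)]]\le(1+o(1))[[g/\nu]]$ as $V\to\infty$.
\end{lem}

\begin{proof}
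Let $[[g/\nu]]=1$ and $V\ge0$. We split the time integral in \eqref{FK} at the times $s_j$ of the diffusive reflections, between which the speed is constant. The part before $s_1$ contributes at most $\Ind_{|v|>V}\,\kappa\nu/(\kappa\nu-\lambda')$. The part between $s_j$ and $s_{j+1}$ contributes at most
\[
2\,E\Big[e^{-\kappa\nu_0s_j/2}\,\frac{(\omega M)(v)}{(\omega M)(r_j)}\Ind_{r_j>V}\Big]\le C\,E\big[e^{-\kappa\nu_0s_j/2}\big]\int_V^\infty\frac{r^3\dd r}{\omega(r)} .
\]
By Lemma~\ref{lem:moments}(i), the sum over $j$ of the last expectations is bounded.
\end{proof}

\subsection{Conclusion}\

\step{Step 1. (The linear problem)} Let $Pf_0=0$ and $Pg(t)=0$. We claim that $D_tf=\kappa\LL f+\kappa g$ has a solution with
\begin{equation}\label{linear}
[[f]]\le C\big(\|f_0\|_{L^\infty_\omega}+[[g/\nu]]\big),
\end{equation}
and that it is the only one locally bounded in $L^\infty_\omega$. By Lemmas~\ref{lem:weights} and~\ref{lem:resolvent}, we can fix $V$ so that $\mathcal G\Ind_{|v|>V}K$ has norm $\vartheta<1$. Hence
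\[
D_tf_1+\kappa\nu f_1=\kappa\Ind_{|v|>V}Kf_1+\kappa g,\qquad f_1(0)=f_0,
\]
has a solution satisfying \eqref{linear}. The operator $\Ind_{|v|\le V}K$ maps $L^\infty_\omega$ to $L^\infty_w$. Put
\[
f_2(t)=\kappa\int_0^tS(t-s)\Ind_{|v|\le V}Kf_1(s)\dd s .
\]
Then $f=f_1+f_2$ solves the problem, and Proposition~\ref{prop:Linfty} gives $[[(1-P)f_2]]\le C[[f_1]]$. Since $\la v\ra^3/\omega$ is integrable, Green's formula gives $Pf=0$. So $Pf_2=-Pf_1$, and \eqref{linear} follows.

The difference $f$ of two solutions satisfies $f=\mathcal G\Ind_{|v|>V}Kf+\mathcal G\Ind_{|v|\le V}Kf$. On a time interval of length $T\le1$ the operator on the right has norm at most $\vartheta+CT$. Thus $f=0$ on successive short intervals.

\step{Step 2. (The nonlinear problem)} To $\tilde f$ we associate the solution of Step 1 with $g=Q(\tilde f,\tilde f)$, which satisfies $Pg=0$. By \eqref{linear} and Lemma~\ref{lem:weights}, if $\eta$ is small this map is a contraction of the ball of radius $2C\|f_0\|_{L^\infty_\omega}$ for $\lambda'=\lambda/2$. This gives existence and decay. The same estimate with $\lambda'=0$, applied to a difference of solutions, gives uniqueness.

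\step{Step 3. (Positivity)} Let $F_0\ge0$ and write $F=F_+-F_-$. We have $\nu[F]\ge(1-C\eta)\nu$ and
\[
Q^+(F,F)\ge-2Q^+(F_+,F_-)\ge-2Q^+(M+C\eta\,\omega^{-1},F_-).
\]
We use \eqref{FK} for $F$ with $A=\kappa\nu[F]$ and split the source at $|v|=V$, as in Step 1. By Lemma~\ref{lem:weights} and the proof of Lemma~\ref{lem:resolvent}, there is $\vartheta'<1$ such that
\[
\sup_{t\le T}\|F_-\|_{L^\infty_\omega}\le(\vartheta'+C\eta+CT)\sup_{t\le T}\|F_-\|_{L^\infty_\omega}.
\]
For small $\eta$ we conclude that $F_-=0$ on successive short intervals. \qed

\end{document}
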